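# Dynamical delocalization in the three-dimensional Anderson model with random hopping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Anderson Hamiltonian on $\mathbb Z^3$ with purely off-diagonal disorder, $t_{ij}\in[c-1/2,c+1/2]$. For the strongest disorder $c=0$, and for all small $|c|$, we prove that dynamical localization fails at the band center. Every sufficiently high moment of the position is unbounded and exceeds a power of $\log t$ along a sequence of times. For a general hopping density, the same conclusion follows from one inequality between two densities of states (DOS).

## 1 Introduction

Strong diagonal disorder localizes all states of a particle on a lattice. Off-diagonal disorder is expected to behave differently [2, 3]. Cain, Römer and Schreiber [1] examined the three-dimensional (3D) Hamiltonian
$$H=\sum_{e=\{i,j\}}t_e\,\big(|i\rangle\langle j|+|j\rangle\langle i|\big),\tag{1}$$
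with independent nearest-neighbor hoppings uniform in $[c-1/2,c+1/2]$. Their transfer-matrix data show extended states around $E=0$ even at $c=0$.

Localization near the band edges has been proved [4]. At the band center, logarithmic transport has been proved for finite chains [5], and strips are treated in [6]. Index arguments give dynamical delocalization in 2D Hall systems [7, 8], but they need a nonzero invariant. The recent proof of absolutely continuous spectrum in 3D [9] concerns weak diagonal disorder. We know of no published proof that (1) is not dynamically localized on $\mathbb Z^3$.

We allow i.i.d. hoppings with any bounded density supported in $[-1,1]$. Let $\mathcal N$ be the DOS measure of $H$, and $\mathcal N_{\rm hex}$ that of the same model on the honeycomb lattice. Put
$$f=\int\log|E|\,d\mathcal N,\qquad f_{\rm hex}=\int\log|E|\,d\mathcal N_{\rm hex}.$$
For $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $E=0$, define
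$$M_p(t)=\mathbb E\sum_x|x|^p\,\big|\langle x|e^{-itH}\chi(H)|0\rangle\big|^2 .$$

**Theorem.** *There are absolute constants $p_0<\infty$ and $c_0>0$ with the following properties.*

*(i) If $f>f_{\rm hex}$, then for every such $\chi$ and every $p\ge p_0$,*
$$\limsup_{t\to\infty}\frac{M_p(t)}{(\log t)^{p/p_0}}=\infty .$$

*(ii) For hoppings uniform in $[c-1/2,c+1/2]$ with $|c|<c_0$, we have $f>f_{\rm hex}$.*

Thus at $c=0$ even localization with power-law tails of sufficiently high order is excluded. Section 2 proves (ii) and shows that slow transport would make the DOS very small at $E=0$. Section 3 derives a contradiction from the phase of a determinant containing two magnetic monopoles.

Several ideas come from earlier work. Statistical symmetries protect against localization in [10]. Monopoles acquire quantum numbers from charges on rotation axes in [11]. Low-energy random hopping is related to dimer coverings in [12]. We also borrow dual potentials from the assignment problem, and the comparison of a minimizer with its translates (see e.g. [13]).

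## 2 Density of States

Let $A$ and $B$ be the even and odd sublattices, and let $\Gamma=+1$ on $A$ and $-1$ on $B$. Edges are written $e=(a,b)$ with $a\in A$. The block of $H$ with rows in $A$ and columns in $B$ is $D$. We write $\lesssim$ for inequalities up to constants. For $\eta=e^{-\Lambda}$, $\Lambda\ge1$, set
$$Z_\eta(H)=|\det(H+\eta\Gamma)|,\qquad f_\eta=\tfrac12\!\int\log(E^2+\eta^2)\,d\mathcal N,$$
$$U_\eta(E)=\tfrac2\pi\arctan\frac E\eta=\tfrac2\pi\int_\eta^\infty{\rm Re}\,(E-iy)^{-1}dy .$$
We use three elementary facts.

**(F1)** For masses $m_x\ge0$, $|\det(H+m\Gamma)|=\sum_S\big(\prod_{x\in S}m_x\big)|\det H_{S^c}|$. The sign of the determinant is $(-1)^{|B|}$.

**(F2)** A bounded change of rank $j$ in the hoppings changes $\log Z_\eta$ by $O(j\Lambda)$, by interlacing. It changes $U_\eta(H)$ by $O(j\Lambda)$ in trace norm, by the resolvent identity. Hence $L^{-3}\mathbb E\log Z_\eta=f_\eta+O(\Lambda/L)$ on a cube or torus of side $L$.

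**(F3)** The variable $\log|\alpha+\beta t_e|-\log(|\alpha|+|\beta|)$ has exponential tails, uniformly in $\alpha,\beta$. By induction, a multi-affine polynomial $P$ in $j$ hoppings, each possibly rescaled, satisfies $\mathbb E\log|P|\ge\mathbb E\log|\text{largest term of }P|-Cj$.

In particular, $f$ and $f_{\rm hex}$ are finite, so $E=0$ is almost surely not an eigenvalue.

### 2.1 Comparison with the honeycomb lattice

We prove part (ii), first for $c=0$.

**A good honeycomb patch.** Realize the honeycomb lattice as a brick wall in $\mathbb Z^2$. Let $\Sigma$ be a $k\times k$ square, $k$ even, with boundary $\partial$. Tile the plane by such squares and raise the masses on their boundaries to $1$. By (F1) this increases the determinant. The resolvent between boundary sites now has norm at most $1$, because $\Gamma H$ is antisymmetric. Cutting an edge between two squares therefore costs $O(1)$. Letting $\eta\to0$ gives
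$$k^2f_{\rm hex}\le\mathbb E\max_{S\subset\partial}X_S+Ck,\qquad X_S=\log|\det H_{\Sigma\setminus S}| .$$
By (F3) and the martingale method, each $X_S\not\equiv-\infty$ obeys $\mathbb Ee^{\lambda(X_S-\mathbb EX_S)}\le e^{C\lambda^2k^2}$ for small $\lambda$. Taking $\lambda=k^{-1/2}$, we find a deterministic $S$ with
$$\mathbb EX_S\ge k^2f_{\rm hex}-Ck^{3/2}.\tag{2}$$

**Deleting edges without loss.** Expand $\det D$ along a row as $X+Y$, where $Y$ is the contribution of one edge. Given the other rows, $X$ is symmetric and unimodal. It is thus a mixture of uniform laws on intervals $[-\alpha,\alpha]$. Hence (compare [14])
$$\mathbb E\log|X+Y|-\mathbb E\log|X|=\mathbb E\,\phi(Y/\alpha)\ge0,\tag{3}$$
$$\phi(s)=\tfrac12\big[(1+s)\log|1+s|+(1-s)\log|1-s|\big]\asymp\log(1+s^2).$$
So deleting edges never increases $\mathbb E\log|\det D|$.

Suppose $X$ has three terms, and call the row *small* if the three hoppings have modulus at most $\delta/2$. This event contributes $\delta^3\mathbb E\phi(Y/\delta\alpha)\le C\delta\,\mathbb E\phi(Y/\alpha)$ to (3). For small $\delta$, we may therefore delete the edge only when the row is not small, again without increasing the expectation.

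**Two coupled layers.** Tile $\mathbb Z^3$ by copies of $\Sigma\times\{0,1\}$. In each tile keep the brick wall $\Sigma\setminus S$ in both layers, and the vertical edges over $S$. The latter factor out and contribute $O(k)$.

Choose $\asymp k^2$ well separated interior $A$-sites $a$ in layer $0$, each with brick-wall neighbors $b_1,b_2,b_3$. Call $a$ *special* if the in-layer parts of the four rows $a$ and $b_i+e_3$ are all small. Keep the vertical edges over $a,b_1,b_2,b_3$ if $a$ is special, and delete all remaining edges. By the preceding paragraph, applied to one edge at a time, this does not increase $\mathbb E\log|\det D|$.

Let $\mathcal T$ be the set of special sites. Expand the determinant $\det D_j$ of layer $j$ along the sites over $\mathcal T$. Its terms are labeled by maps $\mathcal T\to\{1,2,3\}$; let $d_j$ label the largest. Rescaling a row does not change $d_j$, and the sup norm of a row is independent of its direction. Given $\mathcal T$, the maps $d_0,d_1$ are thus independent and identically distributed. So $d_0(a)=d_1(a)$ with probability at least $1/3$.

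Where they agree, replace the two parallel small hoppings by the two vertical edges of their plaquette. This gives a term of the bilayer determinant. Now apply (F3) to the ten hoppings at each special site, namely four vertical ones and three in each layer. We obtain
$$\mathbb E\log|\det D|\ge\mathbb E\log|\det D_0\det D_1|+\big(\tfrac23\log\tfrac1\delta-C\big)\mathbb E|\mathcal T|-Ck .$$
Fix $\delta$ small. Then $\mathbb E|\mathcal T|\gtrsim k^2$, which exceeds the error in (2) for large $k$. Hence there is $g>0$ such that $|V|^{-1}\mathbb E\log|\det H_V|\ge f_{\rm hex}+g$ for all cubes $V$ made of tiles.

For $|c|\le1/2$, (F3) gives $f\ge|V|^{-1}\mathbb E\log|\det H_V|-C|V|^{-1/3}$. The right side is continuous in $c$. Also $f_{\rm hex}$ is an infimum over $\eta$ of continuous functions of $c$. Taking one large $V$ proves (ii). ∎

### 2.2 Slow transport suppresses the DOS

From now on we assume that $f>f_{\rm hex}$ and that the conclusion of (i) fails. Thus $M_p(t)\lesssim\log^\gamma(e+t)$ with $\gamma=p/p_0\ge1$. Section 3 will fix an absolute constant $q$, and we set
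$$\theta=\frac1{4q+14},\qquad p_0=\frac{q+5}\theta .$$

For $y\le1$, write $\chi(H)(H-iy)^{-1}=i\int_0^\infty e^{-yt}e^{-itH}\chi(H)\,dt$. The remaining parts of $U_\eta$ are uniformly smooth functions of $H$ and have bounded moments. Minkowski's inequality gives $\mathbb E\sum_x|x|^p|U_\eta(H)(0,x)|^2\lesssim\Lambda^{2+\gamma}$. Therefore
$$\mathbb E\sum_{|x|>\ell}|U_\eta(H)(0,x)|^2\lesssim\Lambda^{-q-2}\qquad\text{for }\ell\gtrsim\Lambda^\theta.\tag{4}$$

**Proposition 1.** *Under these assumptions, $n(\Lambda):=\mathcal N([-e^{-\Lambda},e^{-\Lambda}])\lesssim\Lambda^{-q}$.*

*Proof.* Let $\Lambda$ be large. We work on a torus of side $L\asymp\Lambda^{q+3}$, with
$$\ell=\Lambda^\theta,\quad K=L^{14},\quad\kappa=50\log L,\quad s=\frac\Lambda{4\ell+4},\quad\rho=\frac s{\kappa^7},\quad R\asymp\frac\rho{\kappa^2}.$$
Here $R$ is even and divides $L$. Also put $\Lambda_1=\Lambda^{1-2\theta}\ll R$ and $\eta_1=e^{-\Lambda_1}$. Distances in this proof are graph distances.

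**Step 1: a gauge with bounded resolvent.** Let $\mathcal M=H+\eta\Gamma$ and $G=\mathcal M^{-1}$. Put
$$g_x=|G(x,x)|=\eta(H^2+\eta^2)^{-1}(x,x)\in[\eta/37,1/\eta].$$
Take an edge $(a,b)$ and $a'\in A\setminus\{a\}$. The modulus of $\det\mathcal M$, with or without the site $a'$, is a nonnegative quadratic in $t_{ab}$. Its leading coefficient is the same quantity with $a$ and $b$ removed. With probability $1-O(1/L)$, every hopping is at least $L^{-7}$ away from the vertices of all its parabolas.

On this event, Jacobi's formula bounds the principal minors of $G$ on $\{a,b\}$ and $\{a',a,b\}$ by $K$ and $Kg_{a'}$. Since $G$ is positive on $A$ and negative on $B$, the first minor has modulus $g_ag_b+G(a,b)^2$. The second has modulus at least $(\sqrt{g_a}|G(a',b)|-\sqrt{g_{a'}}|G(a,b)|)^2$. Thus, for all $a'\in A$,
$$g_ag_b\le K,\qquad g_a\,G(a',b)^2\le4Kg_{a'}.\tag{5}$$

Define $u(a)=\frac12\log g_a$ and $u(b)=\max_{a\sim b}u(a)$, so that $-\Lambda/2-2\le u\le\Lambda/2$. Write $\nabla\psi(e)=\psi(b)-\psi(a)$. The *slack* of an edge or a site is
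$$\sigma(e)=\nabla u(e)\ge0,\qquad\sigma(x)=\Lambda/2-\Gamma(x)u(x)\ge-2 .$$
The matrix $\hat{\mathcal M}=e^{\Gamma u}\mathcal Me^{\Gamma u}$ has entries $t_ee^{-\sigma(e)}$ and $\pm e^{-2\sigma(x)}$. By (5), the entries of its inverse are at most $2K$, so $\|\hat{\mathcal M}^{-1}\|\le2L^{17}$.

Call an entry *tight* if $\sigma\le\kappa$. The other entries are at most $L^{-50}$. Deleting them leaves an invertible matrix $\hat{\mathcal M}_0$ with nearly the same inverse.

Consider the permutations $\pi$ which send every site to itself or to a neighbor. Let $h(\pi)$ be the sum of $(\sigma-\kappa)_+$ over the entries used, and call $\pi$ tight if $h(\pi)=0$. Tight permutations exist because $\det\hat{\mathcal M}_0\neq0$. Let $m_e$ be half the number of uses of $e$, and let $\iota$ be the indicator of the fixed points. For every function $\psi$,
$$\sum_em_e\nabla\psi(e)-\sum_x\iota\,\Gamma\psi=-\sum_x\Gamma\psi=\frac16\sum_e\nabla\psi(e).\tag{6}$$

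**Step 2: comparison with a translate.** Call an edge *steep* if $\sigma(e)\ge s$, and let $n_s$ be the number of steep edges. For an even vector $v$ with $|v|\le\ell+1$, put
$$\Delta(x)=u(x)-u(x+v),\qquad X_v=\{a:\eta g_a\ge1/K,\ \Delta(a)>\Lambda/2\}.$$
We claim that
$$\sum_{a\in X_v}\eta g_a\lesssim\frac{\kappa\ell}\Lambda\,n_s.\tag{7}$$

The diagonal entries on $X_v$ are tight. Multiply them by a variable $\mu$. By (F1), $|\det\hat{\mathcal M}_0|$ becomes a polynomial in $\mu$ with nonnegative coefficients. Its logarithmic derivative at $\mu=1$ is at least $\frac12\sum_{X_v}\eta g_a$, and is at most its degree. So some tight $\pi$ has at least that many fixed points in $X_v$.

Apply (6) to $\psi=1_{\{\Delta>\lambda\}}$ with $\lambda\in[\Lambda/4,\Lambda/2]$, once for $\pi$ and once for its translate by $-v$.

- For $\pi$, we have $\nabla\Delta\le\kappa$ on the edges used, and $\psi=0$ at the fixed points in $B$.
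- For the translate, we have $\nabla\Delta\ge-\kappa$ on the edges used, and $\psi=0$ at the fixed points in $A$.

Subtracting the two identities bounds the number of fixed points of $\pi$ in $X_v$ by $\#\{x:\lambda<\Delta(x)\le\lambda+\kappa\}$. The average of this over $\lambda$ is at most $(4\kappa/\Lambda)\#\{\Delta>\Lambda/4\}$. If $\Delta(x)>\Lambda/4$, a shortest path from $x$ to $x+v$ contains a steep edge. This proves (7).

**Step 3: steep edges freeze many cubes.** Suppose $n_s>0$. Put
$$w(x)=e^{-{\rm dist}(x,\text{ steep edges})/\rho},\qquad w(e)=w(a),\qquad I=\sum_ew(e)\sigma(e)\ge sn_s .$$
Let $n_*$ be the size of a maximal $C\rho$-separated family of steep edges. Then
$$\sum_xw\lesssim n_*\rho^3,\qquad I\gtrsim n_*s\rho^2=n_*\kappa^7\rho^3.\tag{8}$$

The first bound is clear. For the second, fix a tight $\pi$ and a steep edge $(a,b)$. For a set $X$ in one sublattice, its neighborhood $N(X)$ obeys $|N(X)|-|X|\gtrsim|X|^{2/3}$. Indeed, six times this difference is the edge boundary of $X\cup N(X)$.

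Start from a neighbor of $b$ with the same value of $u$, and iterate $X\mapsto\pi(N(X))$ about $\rho$ times. Each step lowers $u$ by at most $\kappa$, so no fixed point is met. We obtain $\gtrsim\rho^3$ sites with $u\ge u(b)-s/3$. Starting from $\pi(a)$ likewise gives $\gtrsim\rho^3$ sites with $u\le u(a)+s/3$. The $L^1$ Poincaré inequality in the surrounding cube of side $C\rho$ now gives (8).

Let $\bar u$ be the average of $u$ over even translations with $|v|_\infty\le2R$. Then $\nabla\bar u\ge0$. Apply (6) to $\psi=w(\bar u-u)$ and an arbitrary $\pi$. We use the four bounds
$$\Gamma(\bar u-u)\le\sigma+2,\quad|\nabla w|\lesssim\frac w\rho,\quad\sum_x w|\bar u-u|\lesssim RI,\quad\Big|\sum_ew(\nabla\bar u-\sigma)\Big|\lesssim\frac R\rho I .$$
Together with (8) they give
$$\sum_em_e\,w(e)\nabla\bar u(e)\lesssim h(\pi)+\kappa\sum_xw+\frac R\rho I\lesssim h(\pi)+\kappa^{-2}I.\tag{9}$$

Partition the torus into cubes $Q$ of side $R$. Let $\sigma(Q)$ be the total slack of the edges with $a\in Q$, and let $I_Q=\sigma(Q)\max_Qw$. Applying (6) to $u1_Q$ with a tight $\pi$ gives $I_Q\le\sigma(Q)\lesssim\Lambda R^2$.

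Only a volume $\lesssim n_*(\kappa\rho)^3$ has $w\ge L^{-10}$. By (8), the cubes with $I_Q<\kappa^3R^3$ therefore contribute only $O(I/\kappa)$ to $\sum_QI_Q\asymp I$. A dyadic decomposition gives a threshold $\tau\ge\kappa^3R^3$ such that $Y=\{Q:I_Q\ge\tau\}$ satisfies $\tau|Y|\gtrsim I/\kappa$. With $V=R^3|Y|$, it follows that
$$n_s\lesssim\frac{\kappa\Lambda}{sR}\,V.\tag{10}$$

In a plaquette, the two pairs of opposite edges have equal total slack. Hence each axis carries a fixed fraction of $\sigma(Q)$ near $Q$. For each $Q\in Y$ and each axis $i$, we can thus choose a sign such that all edges $(a,a\pm e_i)$ in $Q$ with that sign satisfy $w\nabla\bar u\gtrsim\tau/R^3$. Call these edges *forbidden*. The other edges in $Q$ form a stack of honeycomb lattices. By (9), the number $k(\pi)$ of uses of forbidden edges obeys
$$k(\pi)\lesssim\kappa^{-3}h(\pi)+V/\kappa.\tag{11}$$

**Step 4: frozen cubes cost free energy.** Let $H(z)$ be $H$ with the forbidden hoppings multiplied by $z$. Fix $z_0\in(0,1)$. We first find $z\in[0,z_0]$ with
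$$Z_\eta(H(z))\ge e^{-CV/\kappa}Z_\eta(H).\tag{12}$$

In $\hat{\mathcal M}$, multiply the forbidden entries by $z$ and every entry by $e^{\zeta(\sigma-\kappa)_+}$. Write the resulting determinant, divided by $\det\hat{\mathcal M}$, as $\sum_kc_k(\zeta)z^k$. For $|z|=1$ and ${\rm Re}\,\zeta=1$, the perturbation of $\hat{\mathcal M}$ is a bounded matrix of rank at most $V$ plus a matrix of norm $O(L^{-50})$. So $|c_k(\zeta)|\le e^{C\kappa V}$ on this line.

Let $k_0=\lceil CV/\kappa\rceil$ with $C$ large. For $k\ge k_0$, (11) shows that $c_k$ is a sum of exponentials $e^{\zeta h}$ with $h\ge\kappa^3k/C$. The maximum principle in ${\rm Re}\,\zeta\le1$ gives $|c_k(0)|\le e^{C\kappa V-\kappa^3k/C}\le e^{-\kappa k}$.

The polynomial $\sum_{k<k_0}c_k(0)z^k$ is therefore close to $1$ at $z=1$. By Chebyshev's extremal inequality, its modulus is at least $\frac12(z_0/4)^{k_0}$ somewhere on $[0,z_0]$. The remaining terms are negligible, and (12) follows.

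Now put $g=(f-f_{\rm hex})/6$. Choose $\eta_0$ such that the honeycomb analogue of $f_{\eta_0}$ is at most $f_{\rm hex}+g$. Choose $z_0$ so small that $\log Z_{\eta_0}$ varies by at most $g$ per site for $z\in[0,z_0]$.

By (F2) and the bounded-differences inequality, the following holds outside probability $CL^3e^{-R/C}$. Every cube satisfies $\log Z_{\eta_1}(H_Q)\ge R^3(f-g)$, and each of its eight honeycomb stacks satisfies $\log Z_{\eta_0}\le R^3(f_{\rm hex}+2g)$. Since $Z_\eta$ increases with $\eta$,
$$\log Z_{\eta_1}(H_Q)-\log Z_{\eta_1}(H_Q(z))\ge2gR^3\qquad(Q\in Y).$$
Detaching the cubes of $Y$ costs $O(\Lambda_1R^2|Y|)=o(V)$ by (F2). Combining this with (12), we get
$$V\lesssim\log Z_{\eta_1}(H)-\log Z_\eta(H).\tag{13}$$

**Step 5: iteration.** The odd function $F=U_{\eta^2}-U_\eta$ satisfies $F^2\lesssim\eta^2/(E^2+\eta^2)$. Also $F^2\gtrsim1$ for $\eta^2\le|E|\le\eta$. By (4) and (F2),
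$$n(\Lambda)-n(2\Lambda)\lesssim L^{-3}\,\mathbb E\sum_{|a-b|\le\ell}|F(H)(a,b)|^2+\Lambda^{-q-2},$$
where the sum is taken on the torus.

We have $\sum_b|F(H)(a,b)|^2\lesssim\eta g_a$, and likewise with $a$ and $b$ exchanged. Pairs with $\eta g_a<1/K$ or $\eta g_b<1/K$ are thus negligible. For any other pair, (5) gives $g_{a'}\le K^2\eta$ at a neighbor $a'$ of $b$, so $a\in X_{a'-a}$.

There are $O(\ell^3)$ vectors $v$. Put $\Phi(\Lambda)=f_\eta-f$. Then (7), (10), (13) and (F2) yield
$$n(\Lambda)-n(2\Lambda)\lesssim\Lambda^{-2+7\theta}\,\Phi(\Lambda^{1-2\theta})+\Lambda^{-q-1}.$$
Directly from its definition,
$$\Phi(\Lambda)\lesssim n(\Lambda/2)+\int_\Lambda^\infty n(\lambda)\,d\lambda+e^{-\Lambda}.$$
Suppose $\Phi\lesssim\Lambda^{-\alpha}$ with $0\le\alpha\le q$. Since $(7+2q)\theta=\frac12$, summing over dyadic scales gives $n\lesssim\Lambda^{-\min(\alpha+3/2,\,q+1)}$. Hence $\Phi\lesssim\Lambda^{-\min(\alpha+1/2,\,q)}$. Starting from $\alpha=0$, finitely many iterations prove the proposition. ∎

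## 3 Delocalization at the band center

We now show that (4) and Proposition 1 are incompatible with the symmetry of the cubic lattice.

### 3.1 A Poincaré inequality

The following is a variant of Talagrand's inequality [15], proved by a semigroup argument in the spirit of [16]. Let $F$ be a bounded function of finitely many independent variables $\omega_e$. Let $\omega^e$ be $\omega$ with $\omega_e$ resampled, and put $\Delta_eF=F(\omega^e)-F(\omega)$.

**Lemma 2.** *Suppose $|\Delta_eF|\le\sum_jd_{j,e}\,(1_{\mathcal B_j}(\omega)+1_{\mathcal B_j}(\omega^e))$, where the $\mathcal B_j$ are events and each $d_{j,e}\ge0$ is symmetric in $(\omega,\omega^e)$. Then*
$$\mathbb E|F-\mathbb EF|\le\pi\sum_j\mathbb P(\mathcal B_j)^{1/2}\Big(\sum_e\mathbb E\,d_{j,e}^2\Big)^{1/2}.$$

*Proof.* Let $P_t$ resample each coordinate with probability $\beta=1-e^{-t}$. For $|G|\le1$,
$$\mathbb E[(F-\mathbb EF)G]=\tfrac12\int_0^\infty\sum_e\mathbb E[\Delta_eF\,\Delta_eP_tG]\,dt .$$
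Fix $\omega$, let $X$ be its partially resampled version, and put $\varphi_e(y)=\mathbb E[G(X)\mid X_e=y]$. Then $\Delta_eP_tG=(1-\beta)(\varphi_e(\omega_e')-\varphi_e(\omega_e))$. Moreover,
$${\rm Var}\,\varphi_e(X_e)\ge\beta(1-\beta)\,\mathbb E'|\varphi_e(\omega_e')-\varphi_e(\omega_e)|^2 .$$
These variances sum to at most $1$, by Bessel's inequality. Hence $\sum_e\mathbb E'|\Delta_eP_tG|^2\le(e^t-1)^{-1}$ at every $\omega$. Use symmetry to evaluate each indicator at $\omega$, and apply Cauchy–Schwarz. Since $\int_0^\infty(e^t-1)^{-1/2}dt=\pi$, the lemma follows. ∎

### 3.2 The monopole determinant

Let $\mathbf a=(1,1,0)$, and let $\mathcal R(x_1,x_2,x_3)=(x_2,x_1,-x_3)$ be the rotation by $\pi$ about this axis. It preserves both sublattices, and all its fixed sites lie in $A$.

For large $n$, place two *cores* at $-\frac12\mathbf a$ and $(n-\frac12)\mathbf a$. The segment between them contains exactly $n$ sites. Let $r(x)$ be $2$ plus the Euclidean distance to the nearer core. Shell $k$ is $\{2^k\le r<2^{k+1}\}$. Put
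$$\ell_k=\lceil2^{\varepsilon k}\rceil,\qquad\eta_k=e^{-\ell_k},\qquad D_k=\ell_k^{10}.$$
We drop the index when the shell is clear. Finitely many absolute powers $\ell^C$ occur below. We fix $\varepsilon>0$ so that all of them are $\lesssim r^{1/8}$, and set $q=30+23/\varepsilon$. All estimates are uniform in $n$.

**A banded version of ${\rm sgn}\,H$.** Choose odd real polynomials $\mathfrak p_k$ within $\eta_k$ of $U_{\eta_k}$ in $C^3[-7,7]$. For $a$ in shell $k$, set
$$\tilde U(a,b)=\tilde U(b,a)=\mathfrak p_k(H)(a,b)\,1_{\{|a-b|\le\ell_k\}}.$$
Let $d_k(e)$ be the sum of $|\Delta_e\tilde U(a,b)|$ over these entries. By (F2) and the $C^3$ bound, $\|\Delta_e\mathfrak p_k(H)\|_1\lesssim\ell_k$. The absolute sum along any diagonal of a matrix is at most its trace norm. Together with translation invariance, this gives
$$d_k(e)\lesssim\ell_k^4,\qquad\sum_e\mathbb E\,d_k(e)\lesssim2^{3k}\ell_k^4,\qquad\sum_e\mathbb E\,d_k(e)^2\lesssim2^{3k}\ell_k^8.\tag{14}$$

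Let $\Omega$ be the ball of radius $10n$ about the midpoint of the cores. Choose a radial mass $m$ with gradient $O(1/n)$, equal to $0$ up to radius $5n$ and to $1$ beyond $6n$. Put $S=1_\Omega(\tilde U+m\Gamma)1_\Omega$.

Let $\lambda_x(S)$ be the minimum of $\|S\varphi\|$ over unit vectors supported within distance $D$ of $x$. By (4) and Proposition 1, $\mathbb E\|(\tilde U-{\rm sgn}\,H)\delta_y\|^2\lesssim\ell^{-q}$. The operator ${\rm sgn}\,H$ is unitary. Since $\tilde U$ anticommutes with $\Gamma$, a locally constant mass adds in quadrature. Markov's inequality and a union bound therefore give
$$\mathbb P(\mathcal B_k)\lesssim2^{-20k},\qquad\mathcal B_k=\{\lambda_x<0.8\text{ for some }x\text{ in shell }k\}.\tag{15}$$

**The monopole field.** Let $\phi$ be the azimuth about the axis, and let $\vartheta(x)$ be the angle subtended at $x$ by the segment. Thus $\vartheta=\pi$ on the segment and $\vartheta=0$ on the rest of the axis. Using axially symmetric cutoffs on the scale $n$, modify $\vartheta$ in two ways while keeping these axial values. Make it vanish beyond radius $4n$. Within $n/8$ of each core, make it equal to $\pi$ minus the angle between the segment and the direction from that core to $x$. Put
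$$v(x)=\big(\cos\tfrac\vartheta2,\ e^{i\phi}\sin\tfrac\vartheta2\big),$$
with $v=(0,1)$ on the segment. The projection onto $v$ has gradient $O(1/r)$.

Define $T(S)$ by multiplying each entry $S(b,a)$ by $\langle v(b),v(a)\rangle$. The entries $S(a,b)$ and the diagonal are unchanged.

On a set of diameter $\ell^C$, choose the phases of the vectors $v$ so that their overlaps with one of them are positive. All overlaps are then $1+O(\ell^Cr^{-2})$. Since $v$ is constant near the support of $m$, on such a set we have
$$T(S)=\Phi_1S\,\Phi_2+O(\ell^Cr^{-2}),\qquad\Phi_1,\Phi_2\text{ diagonal unitaries}.\tag{16}$$

Choose $r_0$ so large that, with probability at least $0.99$, $\lambda_x\ge0.8$ whenever $r(x)\ge r_0$. Let $X=\{r\le2r_0\}$. Let $\Xi$ be an independent matrix on $X\times X$, with i.i.d. entries uniform in the unit disc. Our observable is
$$\Theta=\frac{\det\mathcal H}{|\det\mathcal H|},\qquad\mathcal H=T(S)+\Xi .$$

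**Symmetry.** We have $v(\mathcal Rx)=J(x)\,{\rm diag}(1,-1)\,v(x)$, where $J=-1$ on the $n$ sites of the segment and $J=1$ elsewhere. Rotate the hoppings by $\mathcal R$ and replace $\Xi$ by $\mathcal R\Xi\mathcal RJ$. This preserves the joint law and turns $\mathcal H$ into $\mathcal R\mathcal H\mathcal RJ$. Hence
$$\Theta\mapsto(-1)^n\,\Theta.\tag{17}$$

### 3.3 Stability of the phase

We also consider matrices $S$ whose entries are taken from two different samples. Call $S$ *regular* if $\lambda_x(S)\ge0.4$ for all $x$ with $r(x)\ge r_0$.

Take a quadratic partition of unity on the scale $D$. Its commutators with $T(S)$ are $O(\ell^4/D)$. For $r_0$ large, (16) then shows that regular $S$ satisfy
$$\|T(S)\varphi\|\ge0.1\|\varphi\|,\quad\|T(S)^*\varphi\|\ge0.1\|\varphi\|\qquad\text{if }\varphi|_X=0.\tag{18}$$

**Invertibility.** By (18), the map $\varphi\mapsto(T\varphi)|_{X^c}$ has a bounded right inverse. Also, the space
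$$\{(\varphi|_X,(T\varphi)|_X):(T\varphi)|_{X^c}=0\}\subset\mathbb C^X\oplus\mathbb C^X$$
has dimension $|X|$. If it makes an angle at least $\delta$ with the graph of $-\Xi$, then $\|\mathcal H^{-1}\|\le C(r_0)/\delta$. To see this, remove the part of $\mathcal H\varphi$ outside $X$ with the right inverse. The angle then controls $\varphi|_X$ and $(T\varphi)|_X$, and (18) controls the rest of $\varphi$.

Almost every graph is transversal to a given subspace, and the Grassmannian is compact. So there is $\delta_0\in(0,1)$ such that, for every regular $S$, $\|\mathcal H^{-1}\|\le1/\delta_0$ with probability at least $0.99$.

Let $\lambda_{\rm in}$ be the minimum of $\|\mathcal H\varphi\|$ over unit vectors supported in $\{r\le4r_1\}$. Fix $r_1$ large in terms of $r_0$ and $\delta_0$. A two-piece partition of unity, with commutator $O(\ell^4/r_1)$, gives
$$S\text{ regular and }\lambda_{\rm in}\ge\delta_0/2\quad\Longrightarrow\quad\|\mathcal H^{-1}\|\lesssim1/\delta_0.\tag{19}$$
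Call $(S,\Xi)$ *admissible* if the left side holds. From now on constants may depend on $r_0,\delta_0,r_1$.

**Lemma 3.** *Let $(S_1,\Xi)$ and $(S_2,\Xi)$ be admissible. Suppose $\Delta=S_2-S_1$ is supported on $W\times W$, where $W$ has diameter $\lesssim\ell^{18}$ and lies at $r\ge r_1$. Then $|\Theta_2-\Theta_1|\lesssim r^{-7/4}\sum_{x,y}|\Delta(x,y)|$.*

*Proof.* Let $S_*=S_1+r^{-2}\Gamma$, with $r$ evaluated at a point of $W$. Then $\|S_*^{-1}\|\le r^2$. For $y\in W$ put
$$\varphi_y=\alpha\sum_{j<\ell^8}(1-\alpha S_*^2)^jS_*\delta_y,\qquad\alpha=\ell^{-6}/C .$$
All vectors here are supported within $D$ of $y$, where $0.09\le S_*^2\le1/\alpha$ as quadratic forms. Hence $\|S_*\varphi_y-\delta_y\|\le e^{-\ell^2/C}$ and $\|\varphi_y\|\lesssim1$.

By (16), $\mathcal H_1\Phi_2^{-1}\varphi_y=\Phi_1\delta_y+O(\ell^Cr^{-2})$. With (19), this gives on $W\times W$
$$\mathcal H_1^{-1}=\Phi_2^{-1}S_*^{-1}\Phi_1^{-1}+O(\ell^Cr^{-2}).$$
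So the $W\times W$ matrix $1+\mathcal H_1^{-1}(\mathcal H_2-\mathcal H_1)$ lies within $O(\ell^Cr^{-2}\|\Delta\|)$ of a conjugate of $1+S_*^{-1}\Delta$.

The first matrix has determinant $\det\mathcal H_2/\det\mathcal H_1$. Its inverse is $1-\mathcal H_2^{-1}(\mathcal H_2-\mathcal H_1)$, which is $O(\ell^C)$. The second has determinant $\det(S_*+\Delta)/\det S_*$, which is positive by (F1). Comparing the two determinants proves the lemma. ∎

**Changing many entries.** Let $S$ and $S'$ both have all $\lambda_x\ge0.6$ for $r\ge r_0$. Suppose their difference has absolute sum $\lesssim\ell_k^5$ in each shell under consideration.

Call a changed entry *large* if it changes by more than $\ell^{-3}/C$, and *small* otherwise. For suitable $C$, any collection of small changes has norm at most $0.1$. There are $O(\ell^8)$ large entries per shell. Join two of them if they lie within $4D$ of each other. The resulting clusters have diameter $O(\ell^{18})$, and the columns in a ball of radius $D$ meet at most one cluster.

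Now change the small entries one symmetric pair at a time, and the clusters one at a time. On each such ball, every intermediate matrix differs from $S$ or from $S'$ only by small changes. All intermediate matrices are therefore regular, and Lemma 3 applies to each step as long as $\lambda_{\rm in}\ge\delta_0/2$.

**Dependence on distant hoppings.** Let $\psi$ be piecewise linear, equal to $0$ below $0.6$ and to $1$ above $0.8$. Define
$$F=\mathfrak c\,\Theta,\qquad\mathfrak c=\psi(\lambda_{\rm in}/\delta_0)\prod_{r(x)\ge r_0}\psi(\lambda_x).$$
We set $F=0$ when $\mathfrak c=0$. Then $\mathbb P(\mathfrak c=1)\ge0.98$, and $F$ obeys (17).

Suppose $\mathfrak c>0$ at both $\omega$ and $\omega^e$. We claim that
$$|\Delta_e\Theta|\lesssim\sum_k2^{-7k/4}d_k(e).$$
If the entries in the shells that meet $\{r\le8r_1\}$ change by more than $\delta_0/C$ in total, this is trivial. Otherwise, change those entries first and use (19). Then change the remaining ones by the procedure above. All intermediate pairs are admissible, so the claim follows from Lemma 3.

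The variation of $\mathfrak c$ is bounded directly from its definition. Altogether,
$$|\Delta_eF|\lesssim\sum_k2^{-7k/4}d_k+\sum_k2^{3k}(d_{k-1}+d_k+d_{k+1})\big(1_{\mathcal B_k}(\omega)+1_{\mathcal B_k}(\omega^e)\big).$$

Let $\mathcal F$ be generated by $\Xi$ and the hoppings within distance $R_0$ of the cores. Apply Lemma 2 conditionally on $\mathcal F$. By (14) and (15), shell $k$ contributes $O(2^{-k/4}\ell_k^4)$, which is summable. Each fixed shell contributes nothing once $R_0$ is large, because $\mathfrak p_k$ is a polynomial. We can thus fix $R_0$ such that, for all large $n$,
$$\mathbb E\big|F-\mathbb E[F\mid\mathcal F]\big|\le0.005.\tag{20}$$

### 3.4 The contradiction

Apply the symmetry only to $\Xi$ and to the hoppings within $R_0$ of the cores. Denote the resulting quantities by a star. This sample has the original law, and it shares its $\mathcal F$-data with the fully rotated sample. By (17) and (20), $\mathbb E|F^*-(-1)^nF|\le0.01$. With probability at least $0.94$, therefore,
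$$\mathfrak c=\mathfrak c^*=1\qquad\text{and}\qquad\big|\Theta^*/\Theta-(-1)^n\big|\le\tfrac12.\tag{21}$$

We now show that $\Theta^*/\Theta$ cannot detect the parity of $n$. Work on the event $\mathfrak c=\mathfrak c^*=1$. Only a fixed number of hoppings has changed. For $R_1$ large, (14) shows that $S^*-S$ has absolute sum $\lesssim\ell_k^5$ in every shell beyond $R_1/4$.

Starting from $S$, change the small entries beyond $R_1$ and the clusters that meet $\{r\ge2R_1\}$. Call the result $S^\circ$, and put $\mathcal H^\circ=T(S^\circ)+\Xi$. By Lemma 3, for $R_1$ large,
$$|\Theta^\circ-\Theta|\lesssim\sum_{2^k\ge R_1/2}2^{-7k/4}\ell_k^5,\qquad\text{so}\quad|\Theta^\circ-\Theta|\le0.1 .$$
The difference $\mathcal H^*-\mathcal H^\circ$ is supported on $W=\{r\le3R_1\}$. Thus $\Theta^*/\Theta^\circ$ is the phase of
$$\det\nolimits_W\big(1+(\mathcal H^\circ)^{-1}(\mathcal H^*-\mathcal H^\circ)\big).\tag{22}$$
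This matrix has fixed size. By (19), it and its inverse are bounded.

Fix $R_2\gg R_1$ and take $n$ very large. Couple the systems $n$ and $n+1$ as follows. They have the same $\Xi$ and the same hoppings near the first core. Near the second core, their hoppings agree after translation by $\mathbf a$. This translation preserves the sublattices and commutes with $\mathcal R$. The polynomials $\mathfrak p_k$ have finite range, and near the cores $v$ does not depend on $n$. We may therefore arrange that $\mathcal H^\circ$ and $\mathcal H^*$ agree in the two systems on $\{r\le2R_2\}$.

For $y\in W$, multiply $(\mathcal H^\circ)^{-1}\delta_y$ in one system by a cutoff on the scale $R_2$. The result solves the equation of the other system up to a commutator of size $O(R_2^{-1/2})$. By (19), the two inverses agree on $W\times W$ up to $O(R_2^{-1/2})$. For $R_2$ large, the phases of (22) then differ by at most $0.1$.

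The two values of $\Theta^*/\Theta$ thus differ by at most $0.3$. But with probability at least $0.88$, (21) holds in both systems, and then they differ by at least $1$. This contradiction proves part (i). ∎

## 4 Conclusions

We have proved that the 3D random hopping model is not dynamically localized at the band center for the strongest disorder $c=0$ considered in [1], nor for nearby values of $c$. This establishes, in the sense of transport, the numerical finding that such disorder cannot localize the whole spectrum. The proof uses neither a weak-disorder expansion nor an a priori Wegner estimate at $E=0$.

The result does not give an interval of extended states, the position of the mobility edge, or the critical exponents. The growth we obtain is logarithmic, and the constants $p_0$ and $c_0$ are not optimized. For $|c|\ge c_0$ the theorem remains conditional on $f>f_{\rm hex}$. We expect this inequality to hold for every hopping density, but have not proved it.
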